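\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Convex domains of constant Levi curvature]{On the Alexandrov problem for the Levi curvature: the convex case in $\CC^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider bounded domains in $\CC^{n+1}$ whose $C^3$ boundary has constant Levi mean curvature. For $n=1$ we prove that every convex domain of this kind is a ball. No symmetry is assumed. This settles the convex case of the Alexandrov problem for the Levi curvature in $\CC^2$. Without convexity, and in every dimension, we reach the same conclusion under explicit bounds on the support function.
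\end{abstract}

\maketitle

\section{Introduction}

A closed hypersurface of constant mean curvature in Euclidean space is a sphere if it is convex (Liebmann), star-shaped (Jellett), or merely embedded (Alexandrov \cite{Al}). For real hypersurfaces of complex space, the natural counterpart of the mean curvature is the Levi curvature. It was introduced by Bedford--Gaveau \cite{BG} and Tomassini \cite{To}, and it measures the pseudoconvexity of a domain. Although the associated equation is degenerate at every point, it has a regularity theory in $\CC^2$, due to Citti--Lanconelli--Montanari \cite{CLM}, and a strong comparison principle, see Montanari--Lanconelli \cite{ML}. Its closed solutions are much less understood. The purpose of this paper is to prove the analogue of Liebmann's theorem in $\CC^2$.

Let $\Omega\subset\CC^{n+1}$, $n\ge1$, be a bounded domain with $C^3$ boundary $M$. We write $X$ for the position vector, $\nu$ for the outer unit normal, $u=\langle X,\nu\rangle$ for the support function, $h=D\nu$ for the shape operator, and $H=\tr h$. Let $J$ denote multiplication by $i$. The vector $T=J\nu$ is tangent to $M$, and its orthogonal complement $\HH$ in the tangent space is the complex tangent space. The \emph{Levi mean curvature} is the average of $h$ over $\HH$,
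\begin{equation}\label{levi}
 \ell=\frac{1}{2n}\bigl(H-\langle hT,T\rangle\bigr).
\end{equation}
A sphere of radius $R$ has $\ell=1/R$. When $n=1$ the Levi form has only one eigenvalue, and $\ell$ is simply called the Levi curvature. In terms of a defining function $\rho$ that is negative in $\Omega$, it is
\[
 \ell=-\frac{1}{(|\rho_{z_1}|^2+|\rho_{z_2}|^2)^{3/2}}
 \det\begin{pmatrix}0&\rho_{\bar z_1}&\rho_{\bar z_2}\\
 \rho_{z_1}&\rho_{z_1\bar z_1}&\rho_{z_1\bar z_2}\\
 \rho_{z_2}&\rho_{z_2\bar z_1}&\rho_{z_2\bar z_2}\end{pmatrix}.
\]
The following question is the subject of \cite{HL1,MM,MT} and of the works cited there.

\smallskip
\emph{The Alexandrov problem for the Levi curvature:} If $\ell$ is constant on the boundary of a bounded domain $\Omega$, must $\Omega$ be a ball?
\smallskip

The two usual proofs of Alexandrov's theorem do not apply. Reflections in real hyperplanes do not preserve complex tangent spaces, which rules out moving planes. The integral proof needs the Minkowski formula, and its analogue $\int_M\ell u=|M|$ is false in general.

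The known positive answers assume either a symmetry or a second condition on the curvature. Hounie--Lanconelli \cite{HL1} solved the problem for Reinhardt domains in $\CC^2$, where it reduces to an ordinary differential equation, and they treated a class of Reinhardt domains in higher dimensions in \cite{HL2}. Klingenberg \cite{Kl} and Monti--Morbidelli \cite{MoMo} obtained classifications under further pointwise hypotheses on the second fundamental form. Martino--Montanari \cite{MM} proved an inequality of Heintze--Karcher type for the Levi curvatures. They deduced the sphere theorem for star-shaped domains whose normalised mean curvature nowhere exceeds the constant Levi curvature. The result closest to ours is that of Martino--Tralli \cite{MT}, a theorem of Jellett type in $\CC^2$ under an additional hypothesis, which covers star-shaped domains with circular symmetry. As far as we know, the problem has remained open for general convex domains in $\CC^2$.

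At a point of $M$ farthest from the origin we have $\ell>0$. Hence a constant value of $\ell$ is positive, and after a dilation it equals $1$.

\begin{theorem}\label{main}
Let $\Omega\subset\CC^{n+1}$ be a bounded domain with $C^3$ boundary and $\ell\equiv1$. Then $\Omega$ is a unit ball in each of the following cases:
\begin{itemize}
\item[(i)] $n=1$ and $\Omega$ is convex;
\item[(ii)] $n=1$ and, for some choice of origin, $u\ge\frac12$ on $M$;
\item[(iii)] $n\ge2$ and, for some choice of origin,
\begin{equation}\label{pinch}
 \frac{3n+2}{5n+3}<u<\frac{3n+2}{n}\quad\text{on }M.
\end{equation}
\end{itemize}
\end{theorem}

Part (i) is the main result, and it does not require strict convexity. Parts (ii) and (iii) do not require convexity at all. Condition \eqref{pinch} holds, for instance, if $\Omega$ is convex and lies between concentric balls of radii $5/8$ and $3$.

Our argument bears some resemblance to the work of Huang--Liu--Xu \cite{HLX} on convex surfaces in $\R^3$ whose Gauss curvature is $u^{1-p}$, which builds on the estimates of Andrews \cite{An} and Andrews--Chen \cite{AC} for curvature flows. They multiply the defect $(\lambda_1-\lambda_2)^2$ of the two principal curvatures by a power of the support function. The power is tuned so that, once the Codazzi equations have been used, the remaining terms have a sign. A similar weighted defect appears here for the two eigenvalues $\lambda_1,\lambda_2$ of the second fundamental form on the complex tangent line of $M\subset\CC^2$. The appropriate function turns out to be
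\begin{equation}\label{Qintro}
 Q=\Bigl(u-\frac12\Bigr)(\lambda_1-\lambda_2)^2+|b|^2,
\end{equation}
where $b$ is the component of $hT$ in $\HH$.

The arguments differ in two main respects. First, in \cite{HLX} the weighted defect is examined at a maximum point. The Levi operator has no ellipticity in the direction $T$, and we integrate instead. We find that $\ell\equiv1$ implies
\[
 \int_MQ=4\bigl(4|\Omega|-|M|\bigr),
\]
and the right side is nonpositive by the inequality of Martino--Montanari.

Second, the weight in \eqref{Qintro} is not automatically nonnegative. Convexity gives $\lambda_1,\lambda_2\le2$, but there is no a priori bound for the curvature in the direction $T$, so Blaschke's rolling theorem is not available. We prove in Proposition \ref{inball} that a bounded convex domain whose normal curvatures are at most $\Lambda$ \emph{in complex tangential directions only} still contains a ball of radius $1/\Lambda$. For $\Lambda=2$ this is exactly the bound $u\ge\frac12$ that \eqref{Qintro} calls for.

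We do not settle the problem for arbitrary nonconvex domains in $\CC^2$, nor for convex domains in higher dimensions without \eqref{pinch}.

The paper is arranged as follows. Section 2 contains the facts from convex geometry that we use, four divergence formulas, and the inequality of Martino--Montanari. In Section 3 we derive two integral identities valid in all dimensions and then treat the three cases of Theorem \ref{main}. A stability estimate for convex domains is given in Corollary \ref{stab}.

\section{Preliminaries}

\subsection{Facts from convex geometry}

We identify $\CC^{n+1}$ with $\R^{2n+2}$, with inner product $\langle\cdot,\cdot\rangle$ and symplectic form $\omega(x,y)=\langle Jx,y\rangle$. For a bounded convex domain $\Omega$ put
\[
 \sigma(x)=\sup\{\langle x,y\rangle: y\in\Omega\}.
\]
This function is continuous and positively homogeneous of degree one, and $u=\sigma(\nu)$ on $M$. If $M$ is $C^2$ and $h$ is positive definite, then $\sigma$ is $C^2$ away from the origin and
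\begin{equation}\label{hess}
 D^2\sigma(\nu)\big|_{\nu^\perp}=h^{-1},
\end{equation}
where $h$ is taken at the point of $M$ with normal $\nu$; see \cite[Section 2.5]{Sch}.

Let $r$ be the radius of a largest ball contained in $\Omega$, and place the origin at its centre. Then $\sigma\ge r$ on the unit sphere. Moreover, there are unit vectors $x_1,\dots,x_m$ and positive numbers $s_1,\dots,s_m$ with
\begin{equation}\label{contact}
 \sigma(x_i)=r,\qquad \sum_is_i=1,\qquad \sum_is_ix_i=0.
\end{equation}
Indeed, otherwise the compact set $\{|x|=1,\ \sigma(x)=r\}$ would lie in an open half-space $\{\langle x,e\rangle>0\}$, and moving the centre slightly in the direction $-e$ would make room for a larger ball.

\subsection{Facts from differential geometry}

In this subsection neither convexity nor constancy of $\ell$ is assumed. Let $\nabla$ and $\dv$ be the connection and the divergence of $M$, and let $X^\top=X-u\nu$. For a tangent vector $Z$ write
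\[
 JZ=\varphi Z-\langle Z,T\rangle\nu .
\]
Thus $\varphi$ is skew-symmetric, $\varphi=J$ on $\HH$, and $\varphi T=0$. We use the formulas $D_YZ=\nabla_YZ-\langle hY,Z\rangle\nu$ and $D_Y\nu=hY$. Since $J$ is parallel, they give
\begin{align}
 \nabla u&=hX^\top, & \nabla_YX^\top&=Y-u\,hY,\label{f1}\\
 \nabla_YT&=\varphi hY, & (\nabla_Y\varphi)Z&=\langle Z,T\rangle hY-\langle hY,Z\rangle T.\label{f2}
\end{align}
In particular $\dv T=\tr(\varphi h)=0$. By the Codazzi equations, $\langle(\nabla_Yh)Z,W\rangle$ is symmetric in $Y,Z,W$.

Split the shape operator as
\[
 hT=cT+b,\qquad hY=SY+\langle b,Y\rangle T\quad(Y\in\HH),
\]
where $c\in\R$, $b\in\HH$, and $S$ is a symmetric endomorphism of $\HH$. Then $\tr S=2n\ell$, $H=2n\ell+c$ and $\nabla_TT=\varphi hT=Jb$. Decompose further
\[
 S=\ell I+E+A,\qquad E=\tfrac12(S-JSJ)-\ell I,\qquad A=\tfrac12(S+JSJ).
\]
Here $E$ is trace-free and commutes with $J$, while $A$ anticommutes with $J$. The three summands are orthogonal for the real Hilbert--Schmidt norm, so
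\begin{equation}\label{normS}
 |S|^2=2n\ell^2+|E|^2+|A|^2 .
\end{equation}
If $n=1$ and $\lambda_1,\lambda_2$ are the eigenvalues of $S$, then
\begin{equation}\label{n1}
 \lambda_1+\lambda_2=2\ell,\qquad E=0,\qquad |A|^2=\tfrac12(\lambda_1-\lambda_2)^2.
\end{equation}
We abbreviate
\begin{equation}\label{GP}
\begin{split}
 G&:=cH-|hT|^2=2n\ell c-|b|^2,\\
 P&:=-\tr(\varphi h\varphi h)=-\tr(JSJS)=2n\ell^2+|E|^2-|A|^2 .
\end{split}
\end{equation}

The first two formulas below are the classical ones behind the Hsiung--Minkowski identities \cite{Hs}, and the third is a form of Yano's formula for the field $T$. Integrated, the fourth is a Minkowski formula of the kind that arises from the first variation of unitarily invariant valuations, see Bernig--Fu \cite{BF}. We prove all four directly.

\begin{lemma}\label{divs}
On $M$ we have
\begin{align}
 \dv X^\top&=2n+1-uH,\label{D1}\\
 \dv\bigl(HX^\top-hX^\top\bigr)&=2nH-u\bigl(4n^2\ell^2-|S|^2+2G\bigr),\label{D2}\\
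 \dv(Jb)&=G-P,\label{D3}\\
 \dv\bigl(cX^\top-\langle hT,X^\top\rangle T+3uJb\bigr)&=2nc+u(2G-3P).\label{D4}
\end{align}
\end{lemma}

\begin{proof}
Formula \eqref{D1} is the trace of the second formula in \eqref{f1}. By the Codazzi equations $HI-h$ is divergence-free. So the left side of \eqref{D2} equals
\[
 \tr\bigl((HI-h)(I-uh)\bigr)=2nH-u(H^2-|h|^2).
\]
Since $|h|^2=|S|^2+2|b|^2+c^2$, this is \eqref{D2}.

Let $\{e_i\}$ be an orthonormal frame of $M$. From $Jb=\varphi hT$ and \eqref{f2},
\[
 \dv(Jb)=\sum_i\langle(\nabla_{e_i}\varphi)hT,e_i\rangle
 +\sum_i\langle\varphi(\nabla_{e_i}h)T,e_i\rangle+\tr(\varphi h\varphi h).
\]
The first sum equals $cH-|hT|^2=G$. By the Codazzi equations the second equals $\tr(\varphi\nabla_Th)$, which vanishes because $\nabla_Th$ is symmetric. This proves \eqref{D3}.

Next, \eqref{f1} and \eqref{f2} give
\begin{align*}
 \dv(cX^\top)&=c(2n+1-uH)+\langle(\nabla_{X^\top}h)T,T\rangle+2\langle hT,\varphi hX^\top\rangle\\
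 &=c(2n+1-uH)+\langle(\nabla_{X^\top}h)T,T\rangle-2\langle Jb,\nabla u\rangle,
\end{align*}
and, as $\dv T=0$,
\[
 \dv\bigl(\langle hT,X^\top\rangle T\bigr)
 =\langle(\nabla_Th)T,X^\top\rangle+\langle Jb,\nabla u\rangle+c-u|hT|^2 .
\]
The derivatives of $h$ cancel in the difference, again by the Codazzi equations. Therefore
\[
 \dv\bigl(cX^\top-\langle hT,X^\top\rangle T\bigr)=2nc-uG-3\langle Jb,\nabla u\rangle .
\]
Adding $3\dv(uJb)=3u(G-P)+3\langle Jb,\nabla u\rangle$ yields \eqref{D4}.
\end{proof}

\begin{lemma}\label{mink}
The following integral formulas hold:
\begin{align}
 \int_M2n\ell c&=\int_M\bigl(2n\ell^2+|E|^2-|A|^2+|b|^2\bigr),\label{M1}\\
 \int_Mu\bigl(2n(n+1)\ell^2+|E|^2-2|A|^2\bigr)&=\int_M\bigl(2n^2\ell+2nc\bigr).\label{M2}
\end{align}
\end{lemma}

\begin{proof}
Formula \eqref{M1} is the integral of \eqref{D3}. In the sum of \eqref{D2} and \eqref{D4} the terms with $G$ cancel, and so
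\[
 \int_Mu\bigl(4n^2\ell^2-|S|^2+3P\bigr)=\int_M2n(H+c).
\]
Insert \eqref{normS}, \eqref{GP} and $H=2n\ell+c$, and divide by $2$ to get \eqref{M2}.
\end{proof}

The next inequality is due to Martino--Montanari \cite{MM}. We recall its short proof in the case that we need.

\begin{proposition}\label{HK}
Let $\Omega\subset\CC^2$ be a bounded domain with $C^3$ boundary and $\ell>0$. Then
\[
 4|\Omega|\le\int_M\frac1\ell .
\]
If $\ell$ is constant and equality holds, then $\Omega$ is a ball.
\end{proposition}

\begin{proof}
Let $f\in C^2(\overline\Omega)\cap C^\infty(\Omega)$ solve $\Delta f=4$ in $\Omega$, $f=0$ on $M$. Consider the one-form
\[
 \vartheta=\langle JDf,\cdot\rangle=\sum_j(f_{x_j}dy_j-f_{y_j}dx_j).
\]
At a given point choose unitary coordinates in which the complex Hessian of $f$ is diagonal. Then $d\vartheta=2p_1\,dx_1\wedge dy_1+2p_2\,dx_2\wedge dy_2$ with $p_1+p_2=2$. Hence $d\vartheta\wedge d\vartheta$ is $8p_1p_2$ times the volume form, and $p_1p_2\le1$.

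On $M$ we have $\vartheta=f_\nu\beta$, where $\beta=\langle T,\cdot\rangle$. For a unit vector $e\in\HH$, the frame $(T,e,Je)$ is positively oriented, and \eqref{f2} gives
\[
 d\beta(e,Je)=\langle he,e\rangle+\langle hJe,Je\rangle=2\ell .
\]
So $\vartheta\wedge d\vartheta$ restricts to $2\ell f_\nu^2$ times the area form. By Stokes' theorem,
\[
 \int_M\ell f_\nu^2=4\int_\Omega p_1p_2\le4|\Omega| .
\]
The Cauchy--Schwarz inequality now gives
\[
 (4|\Omega|)^2=\Bigl(\int_Mf_\nu\Bigr)^2\le\int_M\ell f_\nu^2\int_M\frac1\ell\le4|\Omega|\int_M\frac1\ell .
\]
If equality holds and $\ell$ is constant, then $f_\nu$ is constant on $M$. By Serrin's theorem \cite{Se}, a bounded $C^2$ domain that carries a function $f\in C^2(\overline\Omega)$ with nonzero constant Laplacian, zero boundary values and constant normal derivative is a ball.
\end{proof}

The following example shows that boundedness is essential both in Theorem \ref{main}\,(i) and in Proposition \ref{inball} below.

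\begin{example}\label{tubes}
Let $\Pi\subset\CC^2$ be a real two-plane that is not a complex line. Define $\alpha\in(0,\pi/2]$ by $\cos\alpha=|\omega(e,e')|$, where $e,e'$ is an orthonormal basis of $\Pi^\perp$. On the boundary of the tube of radius $R$ about $\Pi$ we have $h=R^{-1}\tau\otimes\tau$, where $\nu,\tau$ is an orthonormal basis of $\Pi^\perp$. Thus $c=R^{-1}\cos^2\alpha$ and $2\ell=R^{-1}\sin^2\alpha$. The tube of radius $R=\frac12\sin^2\alpha$ is therefore a convex domain with $\ell\equiv1$ and $0\le S\le2I$, and it is arbitrarily thin when $\alpha$ is small. For $\alpha=\pi/2$ it has $u\equiv\frac12$ and $b\equiv0$, so the function $Q$ in \eqref{Qintro} vanishes although $\lambda_1\ne\lambda_2$.
\end{example}

\section{Proof of Theorem \ref{main}}

In any dimension we define
\begin{equation}\label{Q}
 Q=(2u-1)|A|^2+|b|^2,\qquad \delta=|M|-\int_Mu=|M|-(2n+2)|\Omega| .
\end{equation}
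For $n=1$ this $Q$ agrees with \eqref{Qintro}, by \eqref{n1}.

Assume that $\ell\equiv1$. Then \eqref{M1} reads
\begin{equation}\label{intc}
 2n\int_Mc=2n|M|+\int_M\bigl(|E|^2-|A|^2+|b|^2\bigr).
\end{equation}
This allows us to remove the curvature $c$, on which the equation gives no pointwise information, from \eqref{M2}:
\[
 2n(n+1)\int_Mu+\int_Mu\bigl(|E|^2-2|A|^2\bigr)
 =2n(n+1)|M|+\int_M\bigl(|E|^2-|A|^2+|b|^2\bigr).
\]
After rearranging we obtain the first identity,
\begin{equation}\label{I1}
 2n(n+1)\,\delta+\int_MQ+\int_M(1-u)|E|^2=0 .
\end{equation}

For the second identity, integrate \eqref{D1} to get $\int_Muc=|M|+2n\delta$. The integral of \eqref{D2} is
\[
 \int_Mu\bigl(4n^2-2n+4nc-|E|^2-|A|^2-2|b|^2\bigr)=4n^2|M|+2n\int_Mc .
\]
Its left side equals
\[
 (4n^2+2n)(|M|+\delta)-\int_Mu\bigl(|E|^2+|A|^2+2|b|^2\bigr).
\]
Using \eqref{intc} on the right side, we arrive at
\begin{equation}\label{I2}
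 2n(2n+1)\,\delta=\int_M\bigl((u+1)|E|^2+(u-1)|A|^2+(2u+1)|b|^2\bigr).
\end{equation}
Both identities hold for every choice of origin. We begin with part (ii) of the theorem, since part (i) will be reduced to it.

\subsection{Case I, $n=1$ and $u\ge\frac12$}

Here $E=0$, and \eqref{I1} becomes
\[
 4\delta+\int_MQ=0 .
\]
The hypothesis gives $Q\ge0$, and Proposition \ref{HK} gives $\delta=|M|-4|\Omega|\ge0$. Hence $\delta=0$. By the equality case of Proposition \ref{HK}, $\Omega$ is a ball, and its radius is $1$ because $\ell=1$. This proves part (ii). \qed

\subsection{Case II, $n=1$ and $\Omega$ convex}

We have to find an origin for which $u\ge\frac12$. The next two statements hold for every $n\ge1$, and they do not assume that $\ell$ is constant. A real two-plane through the origin is called \emph{isotropic} if $\omega$ vanishes on it.

\begin{lemma}\label{isotropic}
Let $w:\CC^{n+1}\to\R$ be positively homogeneous of degree one, $C^1$ away from the origin, and convex on every isotropic two-plane. Then
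\begin{equation}\label{sum}
 v_1+\dots+v_m=0\quad\Longrightarrow\quad w(v_1)+\dots+w(v_m)\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Two vectors $x,v$ with $\omega(x,v)=0$ lie in a common isotropic plane. (When they are linearly dependent, this uses $n\ge1$.) For such a pair, convexity and homogeneity on that plane give
\begin{align}
 w(x+v)&\le w(x)+w(v),\label{sub}\\
 \langle Dw(x),v\rangle&\le w(v)\qquad\text{if }x\ne0.\label{supp}
\end{align}
In \eqref{supp} we used Euler's relation $\langle Dw(x),x\rangle=w(x)$.

We argue by induction on $m$, allowing some of the $v_i$ to be zero. If $m\le4$, the $v_i$ span a space of dimension at most $3<2n+2$. So there is $x\ne0$ with $\omega(x,v_i)=0$ for all $i$. Summing \eqref{supp} over $v=v_1,\dots,v_m$ gives \eqref{sum}.

Let $m\ge5$ and put $\omega_{ij}=\omega(v_i,v_j)$. If $\omega_{ij}=0$ for some $i\ne j$, replace $v_i,v_j$ by $v_i+v_j$. By \eqref{sub} this does not increase the sum of the values of $w$, and the induction hypothesis applies. So assume that $\omega_{ij}\neq0$ whenever $i\ne j$.

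Draw an arrow $i\to j$ when $\omega_{ij}>0$. Any two distinct indices are joined by exactly one arrow. Since $\sum_j\omega_{ij}=0$, at least one arrow leaves each index, and hence there is a directed cycle. A shortest one has length three: in a longer cycle, the arrow between the first and the third index produces a shorter cycle, whichever way it points. After relabelling we may assume that
\[
 \omega_{12},\ \omega_{23},\ \omega_{31}>0,
\]
and that $\omega_{23}$ is the largest of these numbers. Set
\[
 t_2=\frac{\omega_{31}}{\omega_{23}}\in(0,1],\qquad
 t_3=\frac{\omega_{12}}{\omega_{23}}\in(0,1],\qquad
 x=v_1+t_2v_2+t_3v_3 .
\]
Then
\begin{align*}
 \omega(x,v_1)&=-t_2\omega_{12}+t_3\omega_{31}=0,\\
 \omega(x,v_2)&=\omega_{12}-t_3\omega_{23}=0,\\
 \omega(x,v_3)&=-\omega_{31}+t_2\omega_{23}=0 .
\end{align*}
It follows that
\[
 w(x)\le w(v_1)+t_2w(v_2)+t_3w(v_3).
\]
For $x\ne0$ this comes from \eqref{supp} and Euler's relation, and for $x=0$ it is the case $m=3$ of \eqref{sum}. Combining it with \eqref{sub}, we get
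\begin{align*}
 w(v_1)+w(v_2)+w(v_3)&\ge w(x)+w\bigl((1-t_2)v_2\bigr)+w\bigl((1-t_3)v_3\bigr)\\
 &\ge w\bigl(x+(1-t_2)v_2\bigr)+w\bigl((1-t_3)v_3\bigr).
\end{align*}
The two vectors in the last line add up to $v_1+v_2+v_3$. We have thus replaced three vectors by two without increasing the sum of the values of $w$, and the induction is complete.
\end{proof}

\begin{proposition}\label{inball}
Let $\Omega\subset\CC^{n+1}$ be a bounded convex domain with $C^2$ boundary, and let $\Lambda>0$. Suppose that $\langle hY,Y\rangle\le\Lambda|Y|^2$ for all $Y\in\HH$, at every point of $M$. Then $\Omega$ contains an open ball of radius $1/\Lambda$.
\end{proposition}

\begin{proof}
Assume first that $h$ is positive definite. Place the origin at the centre of a largest inscribed ball, of radius $r$, and define
\[
 w(x)=\sigma(x)-\frac{|x|}{\Lambda}.
\]
Let $x,y$ be any orthonormal basis of an isotropic plane $\Pi$. Then $y$ is orthogonal to $x$ and to $Jx$. So $y\in\HH$ at the point of $M$ with normal $x$. By \eqref{hess} and the Cauchy--Schwarz inequality,
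\[
 D^2w(x)(y,y)=\langle h^{-1}y,y\rangle-\frac1\Lambda\ge\frac1{\langle hy,y\rangle}-\frac1\Lambda\ge0 .
\]
By homogeneity $D^2w(x)(x,\cdot)=0$. Hence the Hessian of $w|_\Pi$ is nonnegative on $\Pi\setminus\{0\}$, and $w$ is convex on every segment of $\Pi$ that misses the origin. The remaining segments are limits of these, so $w$ is convex on $\Pi$.

Now apply Lemma \ref{isotropic} to the vectors $v_i=s_ix_i$ from \eqref{contact}. This gives
\[
 0\le\sum_is_iw(x_i)=r-\frac1\Lambda .
\]

In the general case, take the origin in $\Omega$ and let $g$ be the Minkowski functional of $\Omega$. It is convex, and it is $C^2$ away from the origin. The convex domains $\Omega_\varepsilon=\{g(x)+\varepsilon|x|^2<1\}$ are contained in $\Omega$. Their boundaries have positive definite shape operators and converge to $M$ in $C^2$ as $\varepsilon\to0^+$. So they satisfy the hypothesis with constants $\Lambda_\varepsilon\to\Lambda$. The inradius of $\Omega$ is at least $1/\Lambda_\varepsilon$ for all small $\varepsilon$, and the proposition follows.
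\end{proof}

The ball of radius $1/\Lambda$ shows that this bound is sharp.

We can now prove part (i). Let $n=1$, $\ell\equiv1$ and $\Omega$ be convex. The eigenvalues of $S$ are nonnegative and their sum is $2$, so $S\le2I$. By Proposition \ref{inball}, $\Omega$ contains a ball of radius $\frac12$. With the origin at its centre, convexity gives $u=\sigma(\nu)\ge\frac12$. By Case I, $\Omega$ is a unit ball. \qed

\medskip
The same argument gives an estimate when the Levi curvature is only close to a constant.

\begin{corollary}\label{stab}
Let $\Omega\subset\CC^2$ be a bounded convex domain with $C^3$ boundary and $0<\ell\le1$. Place the origin at the centre of a largest inscribed ball. Then $u\ge\frac12$ and
\[
 \int_M\Bigl[\Bigl(u-\frac12\Bigr)(\lambda_1-\lambda_2)^2+|b|^2\Bigr]\le10\int_M\Bigl(\frac1\ell-1\Bigr).
\]
\end{corollary}

\begin{proof}
As before $S\le2I$, so $u\ge\frac12$. Convexity gives $c\ge0$, and hence $c\ge\ell c$. From \eqref{M2} and \eqref{M1} with $n=1$,
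\[
 \int_Mu\bigl(4\ell^2-2|A|^2\bigr)\ge\int_M(2\ell+2\ell c)=\int_M\bigl(2\ell+2\ell^2-|A|^2+|b|^2\bigr).
\]
By Proposition \ref{HK}, $\int_Mu\ell^2\le\int_Mu=4|\Omega|\le\int_M\ell^{-1}$. Therefore
\[
 \int_MQ\le\int_M\Bigl(\frac4\ell-2\ell-2\ell^2\Bigr)
 =\int_M2(\ell^2+2\ell+2)\Bigl(\frac1\ell-1\Bigr),
\]
and $2(\ell^2+2\ell+2)\le10$.
\end{proof}

\subsection{Case III, $n\ge2$}

Now $E$ need not vanish, and we use both identities. Multiply \eqref{I1} by $2n+1$ and substitute for $\delta$ from \eqref{I2}. The result is
\begin{equation}\label{I3}
\begin{split}
 0=\int_M\Bigl\{&\bigl[(5n+3)u-(3n+2)\bigr]|A|^2+\bigl[3n+2-nu\bigr]|E|^2\\
 &+\bigl[3n+2+2(n+1)u\bigr]|b|^2\Bigr\}.
\end{split}
\end{equation}
Under \eqref{pinch} all three weights are positive. Hence $A$, $E$ and $b$ vanish identically, and $S=I$. The pointwise formula \eqref{D3} then gives
\[
 0=G-P=2n(c-1).
\]
Thus $h=I$, so $X-\nu$ is locally constant and every component of $M$ is a unit sphere. A unit sphere cannot lie in the interior of another one. Since $\Omega$ is bounded and connected, it is a unit ball. This proves part (iii). \qed

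\end{document}
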